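\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IS}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\arcosh}{arcosh}

\title{Embedded minimal surfaces of arbitrarily large diameter\\ in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\noindent{\bf Abstract.} We prove that closed embedded minimal surfaces in the round three-sphere can have arbitrarily large intrinsic diameter. We also find the exact rate: the largest diameter of such a surface with area, genus or Morse index at most $s$ is comparable to $\log s$ as $s\to\infty$. The examples are stacks of Clifford tori, joined by catenoidal necks in a pattern that forces every path across the stack to zigzag.

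\section{Introduction}
\label{Introduction}

We consider closed embedded minimal surfaces $\Sigma$ in the unit sphere $\IS^3$, and we ask how large their intrinsic diameter $\diam\Sigma$ can be. Such surfaces are connected and orientable. We write $|\Sigma|$, $\gen\Sigma$ and $\ind\Sigma$ for the area, the genus and the Morse index, and $\lambda_1(\Sigma)$ for the first nonzero eigenvalue of the Laplacian. These quantities are related by
\begin{equation}\label{known}
\begin{gathered}
\lambda_1(\Sigma)\geqslant 1,\qquad |\Sigma|\leqslant 8\pi(\gen\Sigma+1),\\
\gen\Sigma\leqslant 2\ind\Sigma,\qquad \ind\Sigma\leqslant C(|\Sigma|+\gen\Sigma).
\end{gathered}
\end{equation}
The first inequality is due to Choi and Wang \cite{choi_wang}, and it gives the second when combined with \cite{yang_yau}. The third follows from \cite[Theorem 4.1]{savo} (see \cite{carlotto} for a recent improvement), and the fourth from \cite[Theorem 4.3]{ejiri_micallef}.

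A bound on the area, the genus or the index implies a bound on the diameter. For the genus this is a consequence of the compactness theorem of Choi and Schoen \cite{choi_schoen}. Topping's inequality \cite{topping}, applied in $\IR^4$, gives the linear estimate $\diam\Sigma\leqslant C|\Sigma|$; see \cite{chambers_marxkuo} for other ambient spaces. For immersions no bound by a universal constant is possible, as Lawson's surfaces $\tau_{k,k+1}$ show \cite{lawson}. The embedded case is less clear. The inequality $\lambda_1\geqslant1$ says that an embedded minimal surface inherits a Lichnerowicz-type estimate from the ambient space, however negative its own curvature may be, and it is natural to ask whether it also inherits a Bonnet--Myers theorem. To our knowledge this has not been decided before. The answer is negative.

\begin{thm}\label{existence}
There is an integer $K$ with the following property. Let $n\geqslant2$ and $m\geqslant N^K$ be integers, where $N=(4^{n+1}-1)/3$. Then $\IS^3$ contains a closed embedded minimal surface $\Sigma$ with
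$$
\diam\Sigma\geqslant\frac{n-1}{4},\qquad |\Sigma|\leqslant 4\pi^2N,\qquad \gen\Sigma=1+8m(2N-2-n).
$$
\end{thm}

The surface consists of $N$ sheets close to the Clifford torus, with small catenoidal necks in each of the $N-1$ gaps between them. The first surfaces of this type, with $N=2$, were found by Kapouleas and Yang \cite{kapouleas_yang}. The closest earlier work is that of Wiygul \cite{wiygul}, who treats every $N$ and places the necks of each gap on a fine lattice; in his surfaces one can cross the stack almost vertically. We take from \cite{wiygul} the coordinates, the reflection symmetries and the treatment of the rotationally invariant mode on the necks. We model the sheets on Green functions of the Jacobi operator and solve the equation modulo a finite-dimensional space, following the linearized doubling method of Kapouleas \cite{kapouleas}. Necks arranged along circles are used in \cite{kapouleas,kapouleas_mcgrath}, and stacks with different numbers of necks in different gaps appear, for a free boundary problem, in \cite{kozyrev}.

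What is new here is the pattern of the necks. They lie along two families of circles, at a fixed distance from each other. Most gaps carry both families, but $n$ exceptional gaps carry only one, alternately the first and the second. A path across the stack must therefore travel $n-1$ times between the two families. The difficulty is to find positive neck sizes for which such a configuration is in equilibrium and its sheets do not cross. In Section \ref{Balancing} we show that this can be done if the distances between the exceptional gaps grow geometrically.

We obtain {\em a priori} bounds for the equilibrium problem that are polynomial in $N$. This is why $m$ may be taken polynomial in $N$, and it makes the examples optimal with respect to the genus and the index, as well as the area.

\begin{thm}\label{rate}
Let $q(\Sigma)$ be any one of $|\Sigma|$, $\gen\Sigma$, $\ind\Sigma$. There are constants $c,C>0$ such that, for all large $s$,
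$$
c\log s\leqslant\sup\{\diam\Sigma:\ q(\Sigma)\leqslant s\}\leqslant C\log s,
$$
where the supremum is taken over the closed embedded minimal surfaces in $\IS^3$.
\end{thm}

The new part of Theorem \ref{rate} is the lower bound. The upper bound follows from \eqref{known} by the argument of Gromov and Milman \cite{gromov_milman}. Both theorems are proved in Section \ref{Construction}, apart from a perturbation result which is established in Section \ref{Estimates}. Throughout, $c$ and $C$ denote positive constants independent of $n$ and $m$, and the same holds for the constants implicit in $O(\cdot)$.

\section{A balancing system}
\label{Balancing}

Let $\ell=\pi/(8\sqrt2)$, and let $G$ be the even $2\ell$-periodic function given by
$$
G(y)=\frac{\cos 2(\ell-y)}{4\sin2\ell},\qquad 0\leqslant y\leqslant\ell .
$$
Then $G''+4G$ is the sum of the unit masses at the points of $2\ell\IZ$. We set
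$$
A=G(0),\qquad B=G(\ell),\qquad \hat A=\frac{A}{B^2-A^2},\qquad \hat B=\frac{B}{B^2-A^2},
$$
and we note that
\begin{equation}\label{ratio}
\frac45<\frac AB=\cos2\ell<1 .
\end{equation}

Let $I=\{1,\dots,N-1\}\times\{0,\ell\}$. A pair $(j,p)\in I$ stands for a possible family of necks in the $j$-th gap, along the circles $y\in p+2\ell\IZ$. We write $p'=\ell-p$. For $0\leqslant k\leqslant n+1$ let $j_k=(4^k-1)/3$, so that $j_0=0$, $j_{n+1}=N$ and $j_{k+1}-j_k=4^k$. Let $p_k=0$ for even $k$ and $p_k=\ell$ for odd $k$. The families that are actually present form the set
$$
E=I\setminus\{(j_k,p_k'):\ 1\leqslant k\leqslant n\}.
$$
A vector $t\in\IR^E$ is always extended by zero to all other pairs $(j,p)$. We define
$$
(Dt)_{j,p}=2t_{j,p}-t_{j-1,p}-t_{j+1,p},\qquad V_j(y)=\sum_{p\in\{0,\ell\}}(Dt)_{j,p}\,G(y-p),
$$
and we denote by $V=V[t]\in\IR^I$ the vector with entries $V_{j,p}=V_j(p)$. Up to normalization, $t$ will be the vector of neck radii and $V_j$ the height of the $j$-th gap. The relation $V=V[t]$ is equivalent to
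\begin{equation}\label{inverse}
(Dt)_{j,p}+\hat AV_{j,p}-\hat BV_{j,p'}=0,\qquad (j,p)\in I.
\end{equation}
We look for $\kappa>0$ and $t>0$ such that $V>0$ on $I$ and $V=\kappa t$ on $E$. Inequalities between vectors are meant entrywise.

For a positive vector $\beta\in\IR^E$, consider the operator on $\IR^I$ given by
$$
(Z_\beta W)_{j,p}=(D(\beta W))_{j,p}+\hat AW_{j,p}-\hat BW_{j,p'},
$$
where $\beta W$ is the entrywise product. Its off-diagonal entries are nonpositive, and it is irreducible, because $E$ contains at least one pair $(j,p)$ for each $j$. By the Perron--Frobenius theorem $Z_\beta$ has a simple real eigenvalue $\lambda(\beta)$, continuous in $\beta$, with positive right and left eigenvectors. Pairing with the left eigenvector, we see that if $W>0$ and $Z_\beta W$ is positive, zero or negative, then so is $\lambda(\beta)$.

\begin{lem}\label{sign}
There is $C_1>0$, independent of $n$, such that $\lambda(\beta)<0$ if $\max_E\beta\leqslant 1/C_1$, and $\lambda(\beta)>0$ if $\min_E\beta\geqslant C_1N^3$.
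\end{lem}

\noindent{\sc Proof.} For $W\equiv1$ we have $Z_\beta W\leqslant2\max\beta-1/(A+B)$, which gives the first assertion.

For the second, define $t^0$ as follows. It vanishes at $j=0$ and $j=N$, it satisfies $t^0_{j_k,p_k}=2^k$ and $t^0_{j_k,p_k'}=0$ for $1\leqslant k\leqslant n$, and it is affine in $j$ on each interval $[j_k,j_{k+1}]$. Then $Dt^0=0$ unless $j$ is one of $j_1,\dots,j_n$, while
\begin{align*}
(Dt^0)_{j_k,p_k}&=2^k(4^{1-k}+4^{-k})=5\cdot2^{-k},\\
(Dt^0)_{j_k,p_k'}&\geqslant-2^{k-1}4^{1-k}-2^{k+1}4^{-k}=-4\cdot2^{-k}.
\end{align*}
Let also $b_{j,p}=(j-j_k)(j_{k+1}-j)$ for $j_k\leqslant j\leqslant j_{k+1}$. Then $Db\geqslant-N$ when $j$ is one of $j_1,\dots,j_n$, and $Db=2$ elsewhere. By \eqref{ratio} we can fix $\omega>0$ such that
$$
c_0:=\min\{5-\hat B\omega,\ \hat A\omega-4\}>0.
$$
The vector $t^*=t^0+c_0b/(2N^2)$ is positive on $E$, vanishes off $E$, and is bounded by $CN$. Put $W=t^*/\beta$ on $E$ and $W_{j_k,p_k'}=\omega2^{-k}$. Then $W>0$ and $\beta W=t^*$. Since $2^{-k}\geqslant1/N$, every entry of $Z_\beta W$ is at least
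$$
\min\Big\{\frac{c_0}{N^2},\frac{c_0}{2N}\Big\}-\frac{CN}{\min_E\beta},
$$
and this is positive if $\min_E\beta\geqslant C_1N^3$ with $C_1$ large.\qed

\begin{lem}\label{apriori}
There is $c_1>0$, independent of $n$, such that the following holds with $\delta=c_1N^{-8}$. Suppose that $t>0$ on $E$, $\sum_Et_e=1$, $V=V[t]>0$ on $I$, and $\kappa/2\leqslant V_e/t_e\leqslant2\kappa$ for all $e\in E$. Then $t>\delta$ on $E$, $V>\delta$ on $I$, and $\delta<\kappa<1/\delta$.
\end{lem}

\noindent{\sc Proof.} Let $\beta_e=t_e/V_e$. By \eqref{inverse} we have $Z_\beta V=0$, so $\lambda(\beta)=0$, and Lemma \ref{sign} gives $cN^{-3}\leqslant\kappa\leqslant C$.

Let $s_j=t_{j,0}+t_{j,\ell}$. Summing \eqref{inverse} over $p$ we find
$$
2s_j-s_{j-1}-s_{j+1}=\frac{V_{j,0}+V_{j,\ell}}{A+B}>0 .
$$
Thus $(s_j)$ is concave, vanishes at $j=0,N$ and has sum $1$. It follows that $s_j\geqslant N^{-2}$ for $0<j<N$. Hence for each such $j$ there is $(j,p)\in E$ with $V_{j,p}\geqslant\kappa/(4N^2)\geqslant cN^{-5}$. Equation \eqref{inverse} at $(j,p')$ gives
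$$
\hat BV_{j,p}\leqslant 2t_{j,p'}+\hat AV_{j,p'}\leqslant(4/\kappa+\hat A)V_{j,p'} .
$$
So $V\geqslant cN^{-8}$ on $I$, and $t\geqslant V/(2\kappa)\geqslant cN^{-8}$ on $E$.\qed

\medskip
With this value of $\delta$, let
$$
U=\Big\{(t,\kappa)\in\IR^E\times\IR:\ \sum_Et_e=1,\ t>\delta,\ V[t]>\delta,\ \delta<\kappa<1/\delta\Big\}.
$$
This is a bounded open subset of an affine space of dimension $|E|$. We define $F:\overline U\to\IR^E$ by $F_e(t,\kappa)=V[t]_e-\kappa t_e$.

\begin{prp}\label{degree}
We have $\max_e|F_e|>\delta^2/2$ on $\partial U$, and $\deg(F,U,0)=\pm1$.
\end{prp}

\noindent{\sc Proof.} If $\max_e|F_e|\leqslant\delta^2/2$ at a point of $\overline U$, then $|F_e|\leqslant\kappa t_e/2$, and the point belongs to $U$ by Lemma \ref{apriori}. This proves the first assertion.

By Lemma \ref{sign} there is a constant vector $\beta\equiv1/\kappa$ with $\lambda(\beta)=0$. Take $V>0$ in the kernel of $Z_\beta$, normalized so that $t=\beta V$ has sum $1$. Then $V=V[t]$ by \eqref{inverse}, $(t,\kappa)\in U$ by Lemma \ref{apriori}, and $F(t,\kappa)=0$.

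The linear map $M:t\mapsto V[t]|_E$ is symmetric, and $Mt=\kappa t$. The map $\tilde t\mapsto V[\tilde t\,]$ sends $\ker(M-\kappa)$ injectively into $\ker Z_\beta$, so $\kappa$ is a simple eigenvalue of $M$. Since two positive vectors are never orthogonal, $(t,\kappa)$ is the only zero of $F$. Finally, suppose that $(M-\kappa)\dot t=\dot\kappa t$ and $\sum\dot t_e=0$. Pairing with $t$ gives $\dot\kappa=0$. Then $\dot t$ is a multiple of $t$, and so $\dot t=0$. Hence the zero is nondegenerate.\qed

\begin{rem}\label{between}{\rm
If $(t,\kappa)\in\overline U$, then $V_j(y)\geqslant\delta$ for all $y$. Indeed, $V_j$ is even and $2\ell$-periodic, and on $[0,\ell]$ it equals $(V_{j,0}\sin2(\ell-y)+V_{j,\ell}\sin2y)/\sin2\ell$, which is concave. Also $|V_j'|\leqslant C$.}
\end{rem}

\section{Construction of the surfaces}
\label{Construction}

Let $T=\IR^2/(\sqrt2\pi\IZ)^2$. The map
$$
(x,y,z)\mapsto\big(e^{i\sqrt2x}\sin(z+\tfrac\pi4),\ e^{i\sqrt2y}\cos(z+\tfrac\pi4)\big)
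$$
identifies $T\times(-\frac\pi4,\frac\pi4)$ with an open subset of $\IS^3$, on which the metric is
\begin{equation}\label{metric}
dx^2+dy^2+dz^2+\sin2z\,(dx^2-dy^2).
\end{equation}
The Clifford torus is $\{z=0\}$ and its Jacobi operator is $\Delta+4$.

Let $L=\sqrt2\,m$ and $a=\pi/L$. The reflections in $\{x=0\}$, $\{x=a\}$, $\{y=0\}$ and $\{y=\ell\}$ are isometries, and we call an object {\em invariant} if they all preserve it. On invariant functions on $T$ the nonzero eigenvalues of $-\Delta$ are at least $\min\{2m^2,128\}$. Hence $\Delta+4$ is invertible on these functions, uniformly in $m$.

We take $K$ so large that $\delta\geqslant m^{-1/10}$ and that $m$ exceeds the finitely many absolute constants required below. The parameters of the construction are $(t,\kappa)\in\overline U$ and $\sigma\in[-1,1]^E$. We set
$$
\eps=e^{-\kappa L/2},\qquad\tau_e=\eps t_e,
$$
so that
\begin{equation}\label{sizes}
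e^{-m^2}\leqslant\eps\leqslant e^{-\sqrt m},\qquad \eps/m\leqslant\tau_e\leqslant\eps .
\end{equation}
In particular, any fixed positive power of $\eps$ absorbs a factor $m^C$.

For $e=(j,p)\in E$ let $P_e=(ja+2a\IZ)\times(p+2\ell\IZ)\subset T$. This is an invariant set of $8m$ points, and we denote by $r_e$ the distance to it. For $1\leqslant i\leqslant N$ let $Q_i$ be the union of the sets $P_{j,p}$ with $(j,p)\in E$ and $j\in\{i-1,i\}$. Distinct points of $Q_i$ are at distance at least $a$. When dealing with the $i$-th sheet we write $\rho$ for the horizontal distance to $Q_i$; note that $\rho<1$. The notation $f=O_*(w)$ means that $\rho^k|\nabla^kf|\leqslant m^{C_k}w$ for each $k\geqslant0$, with $C_k$ depending only on $k$.

Let $\Gamma_e$ be the invariant function such that $(\Delta+4)\Gamma_e$ is the sum of the masses $2\pi$ at the points of $P_e$. Let $\Lambda_e=\log\min\{1,r_e/a\}\leqslant0$.

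\begin{lem}\label{green}
For $e=(j,p)$ we have $\Gamma_e=L\,G(y-p)+\Lambda_e+O(1)$ on $T$.
\end{lem}

\noindent{\sc Proof.} After a translation we may assume that $0\in P_e$. The function
$$
h(x,y)=\log\big|1-e^{L(ix-|y|)}\big|=-\sum_{k\geqslant1}k^{-1}e^{-kL|y|}\cos kLx
$$
satisfies $\Delta h=2\pi\sum_{k\in\IZ}\delta_{(2ak,0)}-L\,\delta_{\{y=0\}}$ in $\IR^2$, and it is $O(e^{-L|y|})$ for $L|y|\geqslant1$. Let $\tilde h(x,y)=\sum_{k\in\IZ}h(x,y-2\ell k)$. Then $\tilde h=\Lambda_e+O(1)$, and so $\|\tilde h\|_{L^2(T)}\leqslant C$. The invariant function $R=\Gamma_e-LG-\tilde h$ solves $(\Delta+4)R=-4\tilde h$. Hence $\|R\|_{L^\infty}\leqslant C\|R\|_{H^2}\leqslant C$.\qed

\medskip
The first approximation of the $i$-th sheet is the graph of
$$
u_i=\sum_p\big(\tau_{i-1,p}\Gamma_{i-1,p}-\tau_{i,p}\Gamma_{i,p}\big).
$$
Here and below, terms whose index is not in $E$ are omitted. By Lemma \ref{green}, \eqref{sizes} and interior estimates, $u_i=O_*(\eps)$ where $\rho\geqslant\eps^2$. Moreover,
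\begin{equation}\label{gap}
u_{j+1}-u_j=\eps LV_j(y)+\sum_p\big(2\tau_{j,p}\Lambda_{j,p}-\tau_{j-1,p}\Lambda_{j-1,p}-\tau_{j+1,p}\Lambda_{j+1,p}\big)+O(\eps).
\end{equation}

Fix $e=(j,p)$ and a point of $P_e$, and write $r=r_e$. Let $J_0$ and $Y_0$ be the Bessel functions. The functions $u_{j+1}-\frac\pi2\tau_eY_0(2r)$ and $u_j+\frac\pi2\tau_eY_0(2r)$ are annihilated by $\Delta+4$ in the disc $r<a/2$, and they are $O(m\eps)$ there. By symmetry their gradients vanish at the centre. Therefore there are constants $c_e^\pm$ such that, for $\eps^2\leqslant r\leqslant a/4$,
$$
u_{j+1}=\tau_e\log r+c_e^++O_*(\eps r^2),\qquad u_j=-\tau_e\log r+c_e^-+O_*(\eps r^2).
$$
By \eqref{gap}, $c_e^+-c_e^-=\eps LV_e+O(\eps\log m)$. We define the height of the necks and their two mismatches by
$$
h_e=\tfrac12(c_e^++c_e^-)+\eps\sigma_e,\qquad d_e^\pm=h_e\pm\tau_e\log(2/\tau_e)-c_e^\pm .
$$
Since $2\tau_e\log(2/\tau_e)=\eps L\kappa t_e+O(\eps)$, we obtain
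\begin{equation}\label{mismatch}
d_e^--d_e^+=\eps LF_e(t,\kappa)+O(\eps\log m),\qquad d_e^-+d_e^+=2\eps\sigma_e .
\end{equation}
In particular $|h_e|+|d_e^\pm|\leqslant m^C\eps$.

Fix a smooth cut-off function $\eta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\chi_e=\eta(8r_e/a)J_0(2r_e)$ and $w_e=(\Delta+4)\chi_e$. The function $w_e$ is supported in $\{a/8\leqslant r_e\leqslant a/4\}$. We correct the sheets by setting
$$
\tilde u_i=u_i+\sum_p\big(d^+_{i-1,p}\chi_{i-1,p}+d^-_{i,p}\chi_{i,p}\big).
$$
Near each point of $P_e$, the functions $\tilde u_{j+1}$ and $\tilde u_j$ equal $h_e\pm\tau_e\log(2r/\tau_e)+O_*(\eps r^2)$. The two halves of the Euclidean catenoid with vertical axis through that point, waist radius $\tau_e$ and height $h_e$ are the graphs of
$$
k_e^\pm=h_e\pm\tau_e\arcosh(r/\tau_e),
$$
and $k_e^\pm=h_e\pm\tau_e\log(2r/\tau_e)+O_*(\eps^3/r^2)$ for $r\geqslant2\tau_e$. Thus
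\begin{equation}\label{match}
\tilde u_{j+1}-k_e^+=O_*(\eps^2),\qquad \tilde u_j-k_e^-=O_*(\eps^2)\qquad\mbox{for }\sqrt\eps\leqslant r\leqslant3\sqrt\eps .
\end{equation}
Around each point of $P_e$ we remove the disc $r<\tau_e$ from both sheets. We then replace $\tilde u_{j+1}$ by $\tilde u_{j+1}+\eta(r/\sqrt\eps)(k_e^+-\tilde u_{j+1})$, and we modify $\tilde u_j$ in the same way using $k_e^-$.

The resulting graphs $S_1,\dots,S_N$ join smoothly along the waist circles. They form a closed connected invariant immersed surface $S=S(t,\kappa,\sigma)$, on which $\rho$ is continuous and at least $\eps/m$. We orient $S$ by the unit normal $\nu$ that points upwards on $S_i$ for even $i$ and downwards for odd $i$. For $e=(j,p)$ let $w_e^+$ be the function $(-1)^{j+1}w_e$ on $S_{j+1}$, and let $w_e^-$ be the function $(-1)^jw_e$ on $S_j$, both extended by zero to $S$. Given a small function $\varphi$ on $S$, we denote by $H(\varphi)$ the mean curvature of the normal graph $\exp(\varphi\nu)$. The sign is chosen so that the derivative of $H$ at $0$ is ${\cal J}=\Delta_S+|{\rm II}|^2+2$.

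\medskip
\noindent{\bf Proof of Theorem \ref{existence}.} We proceed in four steps.

\noindent{\sc Step 1.} For each value of the parameters there are a function $\varphi\in C^{2,1/2}(S)$ and numbers $\mu_e^\pm$ such that
\begin{equation}\label{reduced}
H(\varphi)=\sum_{e,\pm}(d_e^\pm+\mu_e^\pm)w_e^\pm,\qquad |\varphi|,\ |\mu_e^\pm|\leqslant\eps^{5/4},\qquad|\nabla\varphi|\leqslant\eps^{1/2}.
\end{equation}
Moreover the $\mu_e^\pm$ depend continuously on the parameters. This is Proposition \ref{perturbation}, proved in the next section.

\noindent{\sc Step 2.} By \eqref{mismatch} and \eqref{reduced}, each component of the continuous map
$$
\Psi(t,\kappa,\sigma)=\Big(\frac{d_e^-+\mu_e^--d_e^+-\mu_e^+}{\eps L},\ \frac{d_e^-+\mu_e^-+d_e^++\mu_e^+}{2\eps}\Big)_{e\in E}
$$
differs from the corresponding component of $(F(t,\kappa),\sigma)$ by $O(m^{-1}\log m)$. By Proposition \ref{degree}, the latter map has degree $\pm1$ in $U\times(-1,1)^E$, and its maximum norm on the boundary is at least $\delta^2/2\geqslant m^{-1/5}/2$. Hence $\Psi$ has a zero, which we fix from now on. At this zero $H(\varphi)=0$, so the normal graph of $\varphi$ is a smooth immersed minimal surface $\Sigma$. In addition,
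\begin{equation}\label{small}
|d_e^\pm|\leqslant\eps,\qquad V_e=\kappa t_e+O(m^{-1}\log m).
\end{equation}

\noindent{\sc Step 3.} We show that $\Sigma$ is embedded. Consider a point of $T$ at distance at least $\sqrt\eps$ from the lattice $a\IZ\times\ell\IZ$, and fix $j$. By \eqref{small}, formula \eqref{gap} also holds for $\tilde u_{j+1}-\tilde u_j$. The terms in it that come from the gaps $j\pm1$ are nonnegative. If $r_e\geqslant a$ for all $e=(j,p)\in E$, Remark \ref{between} gives $\tilde u_{j+1}-\tilde u_j\geqslant\eps L\delta-C\eps$. Otherwise $r_e<a$ for exactly one such $e$. In that case $2\tau_e\Lambda_e\geqslant\tau_e\log\eps=-\eps L\kappa t_e/2$, and by \eqref{small}
$$
\tilde u_{j+1}-\tilde u_j\geqslant\eps L\big(V_e-Ca-\tfrac12\kappa t_e\big)-C\eps\geqslant\tfrac14\eps L\delta^2 .
$$
In both cases $\tilde u_{j+1}-\tilde u_j\geqslant10\eps$.

It remains to look at the part of $S$ over a disc of radius $3\sqrt\eps$ centred at a point of the lattice. Each component of this part is either the graph of some $\tilde u_i$, with oscillation at most $\eps$, or a single neck. By \eqref{match}, and up to errors smaller than $\eps$, each boundary curve of a neck has constant height and the neck lies between these two heights. Over the boundary of the disc the sheets are ordered and $10\eps$ apart. Therefore the components lie in horizontal slabs at mutual distance at least $\eps$.

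Thus $S$ is embedded. Its curvature is at most $Cm/\eps$, and its necks are modelled on catenoids of waist radius at least $\eps/m$, so $S$ has a tubular neighbourhood of width $c\eps/m$. Since $|\varphi|\leqslant\eps^{5/4}$, the surface $\Sigma$ is embedded as well.

\noindent{\sc Step 4.} The surface is made of $N$ tori and $8m|E|$ necks, and $|E|=2N-2-n$. Its genus is therefore $1+8m(2N-2-n)$. The part $\Sigma_i$ of $\Sigma$ corresponding to $S_i$ has area $2\pi^2+o(1)$ as $m\to\infty$, uniformly in $i$ and $n$. Hence $|\Sigma|\leqslant4\pi^2N$.

Consider a path in $\Sigma$ from an interior point of $\Sigma_1$ to an interior point of $\Sigma_N$. The waist curves of the $j$-th gap separate $\Sigma_1\cup\dots\cup\Sigma_j$ from the other sheets. So the path meets the waists of the gaps $j_1,\dots,j_n$, and it first meets them in this order. On the waists of the gap $j_k$, the coordinate $y$ is within $C\eps$ of $p_k+2\ell\IZ$. Between two consecutive meetings, $y$ thus varies by at least $\ell-C\eps$. Since $\ell>0.27$ and $|z|\leqslant m^C\eps$ on $\Sigma$, it follows from \eqref{metric} that each of these $n-1$ portions of the path has length at least $1/4$.\qed

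\medskip
\noindent{\bf Proof of Theorem \ref{rate}.} Take $m=N^K$ in Theorem \ref{existence}. By \eqref{known}, the area, the genus and the index of the resulting surface are at most $CN^{K+1}\leqslant e^{C'n}$. The choice $n=\lfloor(\log s)/C'\rfloor$ gives the lower bound.

For the upper bound, in view of \eqref{known}, it is enough to prove that $\diam\Sigma\leqslant C\log(2+|\Sigma|)$ for every closed embedded minimal surface. Let $R=\frac12\diam\Sigma$, and assume that $R\geqslant 2$. There are two disjoint open intrinsic balls of radius $R$, and one of them has area at most $|\Sigma|/2$. Let $v(r)$ be the area of the concentric ball of radius $r$. The mean curvature vector of $\Sigma$ in $\IR^4$ has length $2$, so the Michael--Simon inequality \cite{michael_simon} gives $v^{1/2}\leqslant C(v'+2v)$ almost everywhere. Hence $v(1)\geqslant c$.

If $f$ vanishes outside our ball of radius $R$, then $(\int f)^2\leqslant\frac12|\Sigma|\int f^2$, and $\lambda_1\geqslant1$ yields $\int f^2\leqslant2\int|\nabla f|^2$. For $r+1\leqslant R$, apply this to the function of the distance that equals $1$ up to radius $r$ and decreases linearly to $0$ at radius $r+1$. We obtain $v(r+1)\geqslant\frac32v(r)$. Thus $|\Sigma|\geqslant c(3/2)^{R}$, as required.\qed

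\begin{rem}{\rm
The upper bound shows that the exceptional gaps have to be sparse: an embedded minimal stack that forces $n$ turns must have exponentially many sheets. Our construction uses the reflections of the Clifford torus to fix the positions of the necks, and it does not decide the corresponding question for hypersurfaces of higher-dimensional spheres.}
\end{rem}

\section{Uniform estimates via weighted norms}
\label{Estimates}

Here we prove the assertion used in Step 1 above. The scheme is the usual one in gluing constructions (cf. \cite{kapouleas,wiygul}). We give the details because the constants must not depend on the number of sheets.

\begin{prp}\label{perturbation}
For every $(t,\kappa,\sigma)\in\overline U\times[-1,1]^E$ there are an invariant function $\varphi\in C^{2,1/2}(S)$ and numbers $\mu_e^\pm$ satisfying \eqref{reduced}. The numbers $\mu_e^\pm$ depend continuously on $(t,\kappa,\sigma)$.
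\end{prp}

\noindent{\sc Proof.} For $\xi\in S$ let $B_\xi$ be the intrinsic ball of radius $\rho(\xi)/10$ about $\xi$, with lengths divided by $\rho(\xi)$. After this rescaling the pieces $B_\xi$ have uniformly bounded geometry: they are pieces of catenoids, or graphs of functions whose derivatives are at most $m^C\sqrt\eps$. We use the norms
$$
\|f\|_{k,\alpha}=\sup_\xi\ \rho(\xi)^{-\alpha}\|f\|_{C^{k,1/2}(B_\xi)},
$$
and the analogous norms on $T\setminus Q_i$ and on a complete catenoid, where $\rho$ is the distance to the axis. All functions are invariant. There are five steps.

\noindent{\sc Step 1.} We claim that $f_0=H(0)-\sum d_e^\pm w_e^\pm$ satisfies
\begin{equation}\label{error}
\|f_0\|_{0,-3/2}\leqslant m^C\eps^{3/2}.
\end{equation}
By \eqref{metric}, the area element of the graph of a function $u$ is
$$
\big(\cos^22u+(1-\sin2u)u_x^2+(1+\sin2u)u_y^2\big)^{1/2}\,dx\,dy.
$$
Hence, for small $u$ and bounded $\nabla u$, the mean curvature of the graph with respect to the upward normal is
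$$
H_{\rm euc}(u)+4u+O\big(|u||\nabla^2u|+|\nabla u|^2+|u|^3\big),
$$
where $H_{\rm euc}(u)=\Delta u+O(|\nabla u|^2|\nabla^2u|)$ is the Euclidean mean curvature. The remainders are smooth expressions in $u,\nabla u,\nabla^2u$, so their derivatives obey the corresponding bounds.

Where $\rho\geqslant\sqrt\eps$, the sheet $S_i$ is the graph of $\tilde u_i+O_*(\eps^2)=O_*(\eps)$, by \eqref{match}. There $f_0=O_*(\eps^2\rho^{-2}+\eps^3\rho^{-4})$. Where $2\tau_e\leqslant\rho\leqslant\sqrt\eps$ we have $H_{\rm euc}=0$, and $f_0=O_*(\eps+\eps^2\rho^{-2})$. Where $\rho\leqslant2\tau_e$, the surface is a Euclidean catenoid, and the metric \eqref{metric}, rescaled by $1/\tau_e$, differs from the Euclidean one by at most $m^C\eps$ in $C^3$. There $f_0=O_*(\eps/\rho)$. In all three regions $f_0=O_*(\eps^2\rho^{-2})$. Since $\rho\geqslant\eps/m$, this gives \eqref{error}.

\noindent{\sc Step 2.} Let ${\cal J}_0$ be the Jacobi operator of a Euclidean catenoid. For compactly supported $f$, invariant under the two vertical reflections, there is a solution of ${\cal J}_0\varphi=f$, linear in $f$, such that
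\begin{equation}\label{neck}
\|\varphi\|_{2,\alpha}\leqslant C\|f\|_{0,\alpha-2}\qquad\mbox{for both }\alpha=\tfrac14\mbox{ and }\alpha=\tfrac12 .
\end{equation}
To see this we may assume, by scaling, that the waist radius is $1$. In conformal coordinates $(s,\theta)$ we have $\rho=\cosh s$, and the equation becomes
$$
\varphi_{ss}+\varphi_{\theta\theta}+\frac{2\varphi}{\cosh^2s}=\tilde f,\qquad\tilde f=\rho^2f .
$$
Suppose that $|\tilde f|\leqslant\cosh^\alpha s$. For the mean of $\tilde f$ in $\theta$, we solve the ordinary differential equation with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$ and $s\tanh s-1$, so the kernel in the variation of constants formula is bounded by $2+|s-s'|$. The solution is therefore bounded by $C\cosh^\alpha s$.

The remaining part of $\tilde f$ is $\pi$-periodic in $\theta$ with zero mean, and $-\partial_\theta^2\geqslant4$ on such functions. So there is a unique solution in $H^1$ of this type. Its $L^2$ norm in $\theta$, say $Y(s)$, tends to zero at infinity and satisfies $Y''\geqslant2Y-C\cosh^\alpha s$ where it is positive. Since $(\cosh^\alpha s)''\leqslant\cosh^\alpha s$, the maximum principle gives $Y\leqslant C\cosh^\alpha s$. Interior Schauder estimates now yield \eqref{neck}.

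\noindent{\sc Step 3.} Let $f$ be a function on $T$ that vanishes near $Q_i$. There are $\varphi$ and $\mu_e$, linear in $f$, such that $(\Delta+4)\varphi=f+\sum_{P_e\subset Q_i}\mu_ew_e$ and
\begin{equation}\label{sheet}
\|\varphi\|_{2,\alpha}+\max|\mu_e|\leqslant m^C\|f\|_{0,\alpha-2}\qquad\mbox{for both }\alpha=\tfrac12\mbox{ and }\alpha=\tfrac34 .
\end{equation}
Indeed, suppose that $|f|\leqslant\rho^{\alpha-2}$, and let $\psi=(\Delta+4)^{-1}f$. Invariant functions are orthogonal to the kernel of $\Delta+4$ on $T$. So $\psi$ is the convolution of $f$ with a fixed Green function, which near the origin is $\frac1{2\pi}\log|\cdot|$ plus a Lipschitz function. The set $Q_i$ has at most $32m$ points, and so the integral of $|f|$ over any disc of radius $r$ is at most $Cmr^\alpha$. Summing over dyadic annuli we obtain $\|\psi\|_{C^{0,\alpha}(T)}\leqslant Cm$.

By invariance $\psi$ is constant on each $P_e$; call its value $-\mu_e$. The function $\varphi=\psi+\sum\mu_e\chi_e$, where the sum has at most four terms, vanishes on $Q_i$. Hence $|\varphi|\leqslant m^C\rho^\alpha$, and Schauder estimates give \eqref{sheet}.

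\noindent{\sc Step 4.} We construct a linear map ${\cal R}:f\mapsto(\varphi,\mu)$ on $S$ such that
\begin{equation}\label{linear}
{\cal J}\varphi=f+\sum_{e,\pm}\mu_e^\pm w_e^\pm,\qquad\|\varphi\|_{2,1/2}+\max|\mu_e^\pm|\leqslant m^C\|f\|_{0,-3/2}.
\end{equation}
By vertical projection on each sheet, we identify each component of $\{\rho\leqslant3\eps^{1/4}\}$ with a part of its catenoid, and $S_i\cap\{\rho\geqslant\frac12\eps^{3/4}\}$ with a part of $T\setminus Q_i$. The corresponding weighted norms are uniformly equivalent. On these two regions the coefficients of $\rho^2{\cal J}$, in the rescaled balls, differ from those of $\rho^2{\cal J}_0$ and $\rho^2(\Delta+4)$ by at most $m^C\rho$ and $m^C\eps/\rho$, respectively. So the differences of the operators have norm at most $m^C\eps^{1/4}$ from $\|\cdot\|_{2,1/2}$ to $\|\cdot\|_{0,-3/2}$.

Let $\|f\|_{0,-3/2}=1$, and write $f=f_1+f_2$ with $f_1=\eta(\rho/\sqrt\eps)f$. In view of their supports,
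$$
\|f_1\|_{0,-7/4}\leqslant C\eps^{1/8},\qquad\|f_2\|_{0,-5/4}\leqslant C\eps^{-1/8}.
$$
We apply Step 2 to $f_1$ on each neck and Step 3 to $f_2$ on each sheet. This gives functions $\varphi_1,\varphi_2$ and, after adjusting signs, numbers $\mu_e^\pm$. They satisfy the estimate in \eqref{linear}, and also
$$
\|\varphi_1\|_{2,1/4}\leqslant C\eps^{1/8},\qquad\|\varphi_2\|_{2,3/4}\leqslant m^C\eps^{-1/8}.
$$
Put
$$
\varphi=\eta(\rho/\eps^{1/4})\,\varphi_1+\big(1-\eta(\rho/\eps^{3/4})\big)\varphi_2 .
$$
The first cut-off equals $1$ on the support of $f_1$, and the second equals $1$ on the supports of $f_2$ and $w_e^\pm$. The terms of ${\cal J}\varphi$ containing derivatives of the cut-offs are supported where $\rho$ is comparable to $\eps^{1/4}$ or to $\eps^{3/4}$. Their $\|\cdot\|_{0,-3/2}$ norms are at most
$$
C\eps^{1/8}(\eps^{1/4})^{-1/4}=C\eps^{1/16}\qquad\mbox{and}\qquad m^C\eps^{-1/8}(\eps^{3/4})^{1/4}=m^C\eps^{1/16}.
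$$
Consequently
$$
\Big\|{\cal J}\varphi-f-\sum\mu_e^\pm w_e^\pm\Big\|_{0,-3/2}\leqslant m^C\eps^{1/16}\leqslant\tfrac12,
$$
and a Neumann series produces ${\cal R}$. All our norms are suprema, and at each point only one neck and one sheet contribute. Hence the constants do not depend on $N$.

\noindent{\sc Step 5.} Write $H(\varphi)=H(0)+{\cal J}\varphi+{\cal Q}(\varphi)$. In the rescaled ball $B_\xi$ the normal displacement is $\varphi/\rho(\xi)$, whose norm is at most $(m/\eps)^{1/2}\|\varphi\|_{2,1/2}$. Thus, on the set $X=\{\|\varphi\|_{2,1/2}\leqslant\eps^{5/4}\}$, Taylor's formula gives
$$
\|{\cal Q}(\varphi)-{\cal Q}(\tilde\varphi)\|_{0,-3/2}\leqslant C(m/\eps)^{1/2}\,\eps^{5/4}\,\|\varphi-\tilde\varphi\|_{2,1/2}.
$$
By this inequality, \eqref{error} and \eqref{linear}, the map that sends $\varphi$ to the first component of ${\cal R}(-f_0-{\cal Q}(\varphi))$ is a contraction of $X$ into itself. At its fixed point the second component satisfies $|\mu_e^\pm|\leqslant m^C\eps^{3/2}$, and \eqref{reduced} follows.

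Finally, consider a convergent sequence of parameters, and identify the corresponding surfaces with the limit surface by equivariant diffeomorphisms close to the identity. The fixed points are bounded in $C^{2,1/2}$, so a subsequence converges in $C^2$. The operations in Steps 2--4 pass to the limit, and the Neumann series converges uniformly. The limit is therefore a fixed point in $X$ for the limit parameters. Since this fixed point is unique, $\mu$ is continuous.\qed

\end{document}
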